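# Complete Invariants for the Smooth Conjugacy of Anosov Diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $C^\infty$ Anosov diffeomorphisms of the $d$-torus can be classified up to smooth conjugacy by numerical invariants if and only if $d\le 3$. On every closed manifold, smooth conjugacy of Anosov diffeomorphisms is an essentially countable Borel relation.

## 1 Introduction

Two nearby Anosov diffeomorphisms are conjugate by a homeomorphism, but as a rule not by a diffeomorphism, since a diffeomorphism preserves the eigenvalues at periodic orbits. On $\mathbb T^2$ this is the only obstruction, by the work of de la Llave, Marco and Moriyón (see [MM], [L1], [L2]). Thus a sequence of numbers determines the smooth conjugacy class.

In higher dimension no complete list of invariants has been found. On $\mathbb T^3$ the periodic data are conjectured to suffice [G1], and this has been proved in many cases (see e.g. [GG], [G2], [GRH], [MP]). On $\mathbb T^d$, $d\ge4$, they do not suffice, as de la Llave showed in [L2]. Gogolev [G1] studied additional moduli near de la Llave's examples, and Gogolev and Leguil [GL] have recently obtained rigidity results there. For the regularity of conjugacies to linear maps we refer to [KSW]. These results concern special classes of maps, and leave open whether *any* list of moduli can be complete.

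Descriptive set theory gives this question a precise meaning (see [Fo]). It has been answered in the negative for the topological conjugacy of general diffeomorphisms by Foreman and Gorodetski [FG], and for the smooth conjugacy of circle diffeomorphisms by Kunde [Ku]. Neither result concerns structurally stable systems.

In this paper we answer the question for the Anosov diffeomorphisms of every torus. Our first theorem says that a uniform limit of smooth conjugacies is smooth, provided the conjugated maps converge to Anosov diffeomorphisms. It follows that complete invariants exist on every torus if the conjugacy is required to be homotopic to the identity. Our second theorem removes this requirement: complete invariants then exist for $d\le3$ and do not exist for $d\ge4$, even locally. For $d\ge6$ we prove a stronger negative result.

The method rests on an a priori estimate along the stable leaves. High derivatives of a conjugacy gain a small factor from the dynamics, a fact which also underlies de la Llave's regularity theorem in [L2]. We show that all the other terms can be absorbed using only a modulus of continuity along the leaves. The estimate therefore applies even to sequences of conjugacies whose homotopy classes diverge, and this settles the case $d=3$. The negative results use skew products of the kind introduced in [L2].

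Sections 2 and 3 contain the statements and the standard facts we need. In Section 4 we prove the estimate and the first theorem. Section 5 treats $d\le3$ and Section 6 treats $d\ge4$. Three auxiliary lemmas are proved in an appendix.

## 2 Notation and Statement of Results

Let $M$ be a closed connected Riemannian manifold. "Smooth" means $C^\infty$. We denote by $\mathcal A(M)$ the set of smooth Anosov diffeomorphisms of $M$ with the $C^\infty$ topology. It is open in $\mathrm{Diff}^\infty(M)$, hence a Polish space.

A *conjugacy from $f$ to $g$* is a homeomorphism $h$ with $hf=gh$. We write $f\sim g$ if $h$ can be taken in $\mathrm{Diff}^\infty(M)$, and $f\approx g$ if in addition it can be taken homotopic to the identity. The $\sim$-class of $f$ is denoted by $[f]$.

Let $E,E'$ be equivalence relations on standard Borel spaces $X,X'$. We say that $E$ is *reducible* to $E'$ if there is a Borel map $I:X\to X'$ such that
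$$x\,E\,y\iff I(x)\,E'\,I(y).$$
If $E'$ is equality on $\mathbb R$, then $I$ is called a *complete numerical invariant*. Every Polish space admits a Borel injection into $\mathbb R$, so this notion covers invariants which are sequences of numbers, continuous functions, probability measures, and so on.

The relation $E$ is *essentially countable* if it is reducible to a Borel equivalence relation with countable classes. Finally, $E_0$ denotes eventual equality of binary sequences.

Our results are the following.

**Theorem 2.1.**

(a) *Let $f_n\to f$ and $g_n\to g$ in $\mathcal A(M)$. Let $h_n:M\to M$ be smooth maps with $h_nf_n=g_nh_n$ which converge uniformly to $h$. Then $h$ is smooth. If the $h_n$ are diffeomorphisms and $h$ is a homeomorphism, then $h\in\mathrm{Diff}^\infty(M)$.*

(b) *The relation $\sim$ is an $F_\sigma$ subset of $\mathcal A(M)^2$, and it is essentially countable.*

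(c) *For every $d\ge2$ the relation $\approx$ on $\mathcal A(\mathbb T^d)$ is closed and has a complete numerical invariant.*

**Theorem 2.2.** *Let $d\ge2$. The relation $\sim$ on $\mathcal A(\mathbb T^d)$ has a complete numerical invariant if and only if $d\le3$. For $d\ge4$ there is a hyperbolic automorphism of $\mathbb T^d$ on no neighborhood of which such an invariant exists.*

**Theorem 2.3.** *For $d\ge6$ the relation $\sim$ on $\mathcal A(\mathbb T^d)$ is not reducible to $E_0$.*

**Remark 2.1.** For $d=2$, Theorem 2.2 also follows from the theorem of de la Llave, Marco and Moriyón. The $F_\sigma$ assertion in Theorem 2.1 can also be deduced from the regularity theorem in [L2]. Our invariant for $d=3$ is abstract, and we do not identify it with the periodic data.

**Remark 2.2.** The negative part of Theorem 2.2 is proved on an explicit curve of real analytic maps. The proof applies equally to bi-Lipschitz, $C^r$ ($r\ge1$) and real analytic conjugacy.

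## 3 Technical Preliminaries

### 3.1 Plaques

Let $B_r$ be the closed Euclidean ball of radius $r$ about $0$. A *stable plaque* of $f\in\mathcal A(M)$ at $x$ is a map $\gamma=\exp_x\circ\,\iota$. Here $\iota:\mathbb R^s\to E^s_f(x)$ is a linear isometry onto the stable space, and $\exp_x$ is the exponential map of the stable leaf with its induced metric. The unstable plaques of $f$ are the stable plaques of $f^{-1}$.

Local stable manifolds are smooth and depend continuously on $(f,x)$ in the $C^\infty$ topology (see [HPS], [KH]). Let $\mathcal K\subset\mathcal A(M)$ be compact. For sufficiently small $r>0$ the stable manifold theorem gives the following properties, uniformly for $f\in\mathcal K$.

**(P1)** The plaques are embeddings of $B_r$, with
$$\tfrac12|v-w|\le \operatorname{dist}(\gamma(v),\gamma(w))\le2|v-w|.$$
They, and suitable left inverses defined near their images, have uniformly bounded derivatives of each order. If $(f_n,x_n)\to(f,x)$, every stable plaque of $f$ at $x$ is a limit of stable plaques of $f_n$ at $x_n$.

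**(P2)** There is $\varepsilon_0>0$ such that, if $\operatorname{dist}(f^nx,f^ny)\le\varepsilon_0$ for all $n\ge0$, then $y\in\gamma(B_r)$ for every stable plaque $\gamma$ at $x$.

**(P3)** There are $C_0$ and $N$ such that $\|Df^n|E^s_f\|\le C_0$ for all $n\ge0$ and $\|Df^N|E^s_f\|\le1/4$. Let $\gamma,\gamma'$ be stable plaques at $x$ and $f^Nx$. Then $\gamma'^{-1}f^N\gamma$ fixes $0$ and has derivative of norm at most $1/2$ on $B_r$. Its inverse is defined on $B_{r'}$, for a uniform $r'>0$. Both maps have uniformly bounded derivatives of each order.

We shall use Journé's theorem [J] in the following form.

**(J)** *Let $u$ be a continuous function on $M$, let $f\in\mathcal A(M)$ and let $\rho>0$. Suppose that for each $m$ the norms $\|u\circ\gamma\|_{C^m(B_\rho)}$ are bounded as $\gamma$ ranges over the stable and unstable plaques of $f$. Then $u$ is smooth.*

For maps into $M$ we apply this after embedding $M$ in a Euclidean space.

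### 3.2 Topological conjugacies

We give $\mathrm{Homeo}(M)$ the uniform topology, for which it is a separable topological group. Structural stability [KH] takes the following form.

**(S)** *Every $f\in\mathcal A(M)$ has an open neighborhood $\mathcal U$ carrying a continuous map $g\mapsto H_g\in\mathrm{Homeo}(M)$, such that $H_f=\mathrm{id}$ and $H_g$ is a conjugacy from $f$ to $g$.*

Let $Z(f)$ be the group of homeomorphisms commuting with $f$. Since $f$ is expansive, $Z(f)$ is discrete, hence countable. So there are at most countably many conjugacies between two given Anosov diffeomorphisms.

**Lemma 3.2.1.** *Let $f_0\in\mathcal A(M)$, let $\mathcal F\subset\mathcal A(M)$, and for each $g\in\mathcal F$ let $H_g$ be a conjugacy from $f_0$ to $g$. Let $\mathcal G$ be a subgroup of $\mathrm{Homeo}(M)$, and put $g\,R\,g'$ if $H_{g'}H_g^{-1}\in\mathcal G$. Then the members of $\mathcal F$ which are $\mathcal G$-conjugate to a given $g\in\mathcal F$ form countably many $R$-classes.*

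**Proof.** For each such $g'$ choose a conjugacy $h_{g'}\in\mathcal G$ from $g$ to $g'$. Then $c_{g'}=H_{g'}^{-1}h_{g'}H_g$ lies in the countable group $Z(f_0)$. If $c_{g'}=c_{g''}$, then $H_{g''}H_{g'}^{-1}=h_{g''}h_{g'}^{-1}\in\mathcal G$. ∎

Now let $M=\mathbb T^d$. A tilde will denote a lift to $\mathbb R^d$. By the theorem of Franks and Manning ([Fr], [Ma]), the matrix $A=f_*\in GL(d,\mathbb Z)$ is hyperbolic, and there is a conjugacy $H$ from $A$ to $f$ which is homotopic to the identity. In particular $f$ is transitive. The map $\tilde H^{-1}$ sends the lifted stable and unstable leaves of $f$ to translates of the stable and unstable spaces $E^s,E^u$ of $A$.

Every $c\in Z(A)$ has the form
$$c(x)=Cx+b,\qquad C\in GL(d,\mathbb Z),\quad CA=AC,\quad Ab=b\ \text{ in }\mathbb T^d. \tag{3.2.1}$$
Indeed, put $C=c_*$. After subtraction of a constant, $\eta=\tilde c-C$ is a bounded solution of $\eta\circ A=A\eta$, so it vanishes. There are only finitely many possible $b$. Hence only finitely many elements of $Z(f)$ are homotopic to the identity.

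### 3.3 Selectors

A *selector* for an equivalence relation is a map which is constant on each class and sends that class to one of its points. We use [Ke, Theorem 12.16].

**(K)** *An equivalence relation on a Polish space has a Borel selector if its classes are closed and the saturation of every open set is Borel.*

A Borel selector, followed by a Borel injection into $\mathbb R$, is a complete numerical invariant. Its fixed points form a Borel set meeting each class exactly once.

## 4 The a priori estimate

### 4.1 Sequences of contractions

We write $\|D^mu\|$ for the supremum of the norm of $D^mu$ as a multilinear map. A *modulus* is a nondecreasing function $\omega$ with $\omega(t)\to0$ as $t\to0$.

**Lemma 4.1.1.** *Let $B'$ be a closed ball in $\mathbb R^{s'}$. For $j\ge0$ let $F_j:B_\rho\to B_\rho$, $u_j:B_\rho\to B'$ and $G_j:B'\to\mathbb R^{s'}$ be smooth maps such that*
$$u_j=G_j\circ u_{j+1}\circ F_j. \tag{4.1.1}$$
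*Assume that*

(i) *$\|DF_j\|\le1/2$, and $\|D^iF_j\|,\|D^iG_j\|\le\Lambda_i$ for all $i\ge1$;*

(ii) *$|u_j(v)-u_j(w)|\le\omega(|v-w|)$ for a modulus $\omega$;*

(iii) *$\sup_j\|D^mu_j\|<\infty$ for every $m$.*

*Then $\sup_j\|D^mu_j\|\le C_m$ for every $m\ge1$, where $C_m$ depends only on $m$, $\rho$, $\omega$, the $\Lambda_i$ and the dimensions.*

**Proof.** By Lemma A.1 with $\delta=\rho$, it suffices to treat large $m$. We therefore assume $m\ge2$ and $\Lambda_12^{-m}\le1/2$. Put
$$L^m=\sup_j\|D^mu_j\|,$$
which is finite by (iii). Let $0<\varepsilon<1$. Below, $C$ denotes constants which depend only on $m$, the $\Lambda_i$ and the dimensions. Suppose that
$$L\ge\max(1,1/\rho)\qquad\text{and}\qquad\omega(1/L)\le\varepsilon^m. \tag{4.1.2}$$
Lemma A.1 with $\delta=\varepsilon/L$ gives
$$\|D^iu_j\|\le C\varepsilon^{m-i}L^i\le C\varepsilon L^i,\qquad1\le i<m.$$

Put $w_j=u_{j+1}\circ F_j$. The only term of $D^mw_j$ which contains $D^mu_{j+1}$ is $D^mu_{j+1}(DF_j,\dots,DF_j)$. Hence
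$$\|D^iw_j\|\le C\varepsilon L^i\quad(1\le i<m),\qquad\|D^mw_j\|\le(2^{-m}+C\varepsilon)L^m.$$
By (4.1.1), $D^mu_j$ is the sum of $DG_j\,D^mw_j$ and of a bounded number of terms
$$D^qG_j(D^{i_1}w_j,\dots,D^{i_q}w_j),\qquad q\ge2,\quad i_1,\dots,i_q\ge1,\quad i_1+\dots+i_q=m.$$
Each of the latter has norm at most $C\varepsilon L^m$. Taking the supremum over $j$ we obtain
$$L^m\le\left(\tfrac12+C\varepsilon\right)L^m.$$

Fix $\varepsilon$ so that $C\varepsilon\le1/4$. Then the last inequality is impossible, so (4.1.2) fails. Since $\omega(t)\to0$ as $t\to0$, this bounds $L$ in terms of the stated quantities. ∎

### 4.2 The estimate along the leaves

**Proposition 4.2.1.** *Let $\mathcal K\subset\mathcal A(M)$ be compact, let $r$ be as in Section 3.1, and let $\omega$ be a modulus. There are $\rho>0$ and constants $C_m$ with the following property. Suppose that $f,g\in\mathcal K$, that $h:M\to M$ is smooth with $hf=gh$, and that*
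$$\operatorname{dist}(h\gamma(v),h\gamma(w))\le\omega(|v-w|),\qquad v,w\in B_r, \tag{4.2.1}$$
*for every stable plaque $\gamma$ of $f$. Then $\|h\circ\gamma\|_{C^m(B_\rho)}\le C_m$ for all such $\gamma$ and all $m$.*

**Proof.** Choose $\rho>0$ with $C_0\rho\le r$, $\omega(C_0\rho)\le\varepsilon_0$ and $2\omega(\rho)\le r'$.

Let $\gamma$ be a stable plaque of $f$ at $x$, and let $\sigma$ be a stable plaque of $g$ at $h(x)$. If $v\in B_\rho$, the distance from $f^n\gamma(v)$ to $f^nx$ within the leaf is at most $C_0\rho$. By (4.2.1),
$$\operatorname{dist}(g^nh\gamma(v),g^nh(x))\le\omega(C_0\rho)\le\varepsilon_0,\qquad n\ge0.$$
By (P2), $h\gamma(B_\rho)\subset\sigma(B_r)$. By (P1), the smooth map $\sigma^{-1}h\gamma$ has modulus $2\omega$ and sends $B_\rho$ into $B_{r'}$.

Now put $\gamma_0=\gamma$ and $\sigma_0=\sigma$. For $j\ge1$ choose stable plaques $\gamma_j$ of $f$ at $f^{Nj}x$ and $\sigma_j$ of $g$ at $g^{Nj}h(x)$. Define
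$$u_j=\sigma_j^{-1}h\gamma_j,\qquad F_j=\gamma_{j+1}^{-1}f^N\gamma_j,\qquad G_j=\sigma_j^{-1}g^{-N}\sigma_{j+1}.$$
These maps satisfy (4.1.1) on $B_\rho$. Condition (i) of Lemma 4.1.1 follows from (P3), and (ii) has just been checked. Condition (iii) follows from (P1) and the smoothness of $h$. Since $h\gamma=\sigma_0u_0$, the lemma gives the result. ∎

**Remark 4.2.1.** The smoothness of $h$ is used only qualitatively. The constants do not depend on the behavior of $h$ across the leaves, nor on its homotopy class.

### 4.3 Passing to the limit and the proof of Theorem 2.1

**Proof of (a).** The maps $f_n,g_n,f,g$ form a compact set, and the $h_n$ have a common modulus of continuity. Thus Proposition 4.2.1 applies with constants independent of $n$.

A stable plaque $\gamma$ of $f$ is a limit of stable plaques $\gamma_n$ of $f_n$, and then $h_n\gamma_n\to h\gamma$ uniformly. By the Arzelà–Ascoli theorem, $h\gamma$ is smooth on $B_\rho$ and $\|h\gamma\|_{C^m(B_\rho)}\le C_m$. The same argument for the inverses of $f_n,g_n$ treats the unstable plaques. By (J), $h$ is smooth.

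For the last assertion, apply this also to $h_n^{-1}\to h^{-1}$. ∎

**Proof of (b).** Cover $\mathcal A(M)$ by countably many neighborhoods $\mathcal U_i$ as in (S), with centers $f_i$ and conjugacies $H^i_g$. For a conjugacy $c$ from $f_i$ to $f_j$, the set
$$\{(g,g')\in\mathcal U_i\times\mathcal U_j:\ H^j_{g'}\,c\,(H^i_g)^{-1}\in\mathrm{Diff}^\infty(M)\} \tag{4.3.1}$$
is closed in $\mathcal U_i\times\mathcal U_j$ by (a). The relation $\sim$ is the union of these countably many sets, so it is $F_\sigma$.

Let $R_i$ be the set (4.3.1) with $j=i$ and $c=\mathrm{id}$. It is a closed equivalence relation on the Polish space $\mathcal U_i$. We claim that the saturation of an open set $\mathcal V\subset\mathcal U_i$ is open.

Let $g\in\mathcal V$ and $g\,R_i\,g'$, and put $h=H^i_{g'}(H^i_g)^{-1}$. If $k'$ is near $g'$, then $k=h^{-1}k'h$ is near $g$, so $k\in\mathcal V$. Moreover $(H^i_{k'})^{-1}hH^i_k$ belongs to the discrete group $Z(f_i)$ and is near the identity. It is therefore the identity, and $k\,R_i\,k'$. This proves the claim.

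By (K), $R_i$ has a Borel selector $s_i$. Let $Y$ be the union of the fixed point sets of the $s_i$. It is a Borel set, and by Lemma 3.2.1 it meets each class $[f]$ in a countable set. Put $s(g)=s_i(g)$, where $i$ is the least index with $g\in\mathcal U_i$. Then $s$ is Borel, takes values in $Y$, and satisfies $s(g)\sim g$. So it reduces $\sim$ to its restriction to $Y$, which is a Borel relation with countable classes. ∎

**Proof of (c).** Let $f_n\to f$ and $g_n\to g$, and let $h_n$ realize $f_n\approx g_n$. By (S) there are conjugacies $H_n\to\mathrm{id}$ from $f$ to $f_n$ and $H_n'\to\mathrm{id}$ from $g$ to $g_n$. For large $n$, the map $H_n'^{-1}h_nH_n$ is a conjugacy from $f$ to $g$ which is homotopic to the identity. There are only finitely many such maps. Hence a subsequence of $h_n$ converges uniformly to one of them, and $f\approx g$ by (a).

Thus $\approx$ is closed. It is the orbit relation of a group acting by homeomorphisms, so saturations of open sets are open, and (K) applies. ∎

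## 5 Proof of Theorem 2.2 in dimensions two and three

### 5.1 Diverging conjugacies

When the homotopy classes of the conjugacies diverge there is no limiting conjugacy. The estimate then forces a part of the linearizing map to be smooth. Let $\pi^s$ be the projection onto $E^s$ along $E^u$.

**Proposition 5.1.1.** *Let $A\in GL(d,\mathbb Z)$ be hyperbolic, and let $f_n\to f$ and $g_n\to g$ in $\mathcal A(\mathbb T^d)$. Let $H_n,H,H_n',H'$ be conjugacies homotopic to the identity from $A$ to $f_n,f,g_n,g$ respectively, with $H_n\to H$ and $H_n'\to H'$ uniformly. Let $c_n\in Z(A)$ have linear parts $C_n$. Assume that*

(i) *$h_n=H_n'c_nH_n^{-1}$ is smooth;*

(ii) *$C_n|_{E^s}$ converges to a linear map $P$;*

(iii) *$C_ne=\alpha_ne$ with $|\alpha_n|\to\infty$, for a vector $e$ such that $\mathbb Re$ is dense in $\mathbb T^d$.*

*Then $P\pi^s\tilde H^{-1}$ is smooth on $\mathbb R^d$.*

**Proof.** For $y\in\mathbb T^d$ and $v\in\mathbb R^d$ put
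$$\Delta(y,v)=\tilde H'(\tilde y+v)-\tilde H'(\tilde y),$$
and define $\Delta_n$ in the same way from $H_n'$. These functions do not depend on the lifts. They are uniformly continuous, and $\Delta_n\to\Delta$ uniformly. Since $\tilde H'-\mathrm{id}$ is periodic,
$$\int_{\mathbb T^d}\Delta(y,v)\,dy=v. \tag{5.1.1}$$

For a stable plaque $\gamma$ of $f_n$ at $H_n(x)$ put
$$v_{n,\gamma}(w)=\tilde H_n^{-1}\tilde\gamma(w)-\tilde H_n^{-1}\tilde\gamma(0)\in E^s.$$
Then
$$\tilde h_n\tilde\gamma(w)-\tilde h_n\tilde\gamma(0)=\Delta_n\big(c_n(x),\,C_nv_{n,\gamma}(w)\big). \tag{5.1.2}$$
The maps $v_{n,\gamma}$ have a common modulus of continuity, and the $C_n|_{E^s}$ are bounded. So (4.2.1) holds with a modulus independent of $n$. By Proposition 4.2.1, the functions (5.1.2) are bounded in every $C^m(B_\rho)$, uniformly in $n$ and $\gamma$.

Now fix a stable plaque $\gamma$ of $f$ at a point $H(x)$, and put
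$$v_\gamma(w)=\tilde H^{-1}\tilde\gamma(w)-\tilde H^{-1}\tilde\gamma(0).$$
Let $y\in\mathbb T^d$ be arbitrary. The map $c_n$ sends the segment $\{x+te:|t|\le|\alpha_n|^{-1/2}\}$ to a segment parallel to $e$ whose length tends to infinity. By (iii) there are therefore points $x_n\to x$ with $c_n(x_n)\to y$.

Choose stable plaques $\gamma_n$ of $f_n$ at $H_n(x_n)$ which converge to $\gamma$, and pass to the limit in (5.1.2). We find that the functions
$$w\mapsto\Delta(y,Pv_\gamma(w))$$
are smooth, and bounded in every $C^m(B_\rho)$ uniformly in $y$ and $\gamma$. Integrating in $y$ and using (5.1.1), we obtain the same bounds for $Pv_\gamma$.

Thus $P\pi^s\tilde H^{-1}$ has uniformly bounded derivatives of each positive order along the stable plaques of $f$. It is constant along the unstable ones. We conclude by applying (J) to the periodic function $P\pi^s(\tilde H^{-1}-\mathrm{id})$. ∎

### 5.2 The invariant

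Let $d\in\{2,3\}$, let $f\in\mathcal A(\mathbb T^d)$, and put $A=f_*$. The characteristic polynomial of $A$ has no root $\pm1$, so it is irreducible over $\mathbb Q$. Hence the eigenvalues are simple, and every real eigenline is dense in $\mathbb T^d$.

Suppose that $d=3$ and that $A$ has three real eigenvalues $\lambda_i$. Let $e_i$ be corresponding eigenvectors, with dual basis $\ell_i$. Choose a conjugacy $H$ from $A$ to $f$ homotopic to the identity, and define
$$S(f)=\{\lambda_i:\ \ell_i\circ\tilde H^{-1}\text{ is smooth}\}.$$
In all other cases put $S(f)=\varnothing$.

By (3.2.1), $S(f)$ does not depend on the choice of $H$. It is invariant under $\sim$. Indeed, if $g=hfh^{-1}$ and $h_*=C$, we may use for $g$ the conjugacy $hHC^{-1}$ and the forms $\ell_iC^{-1}$. The resulting functions are $\ell_i\tilde H^{-1}\tilde h^{-1}$.

The map $S$ takes countably many values, and it is Borel. To see the latter, note that by (S) the function $\ell_i(\tilde H^{-1}-\mathrm{id})\in C(\mathbb T^3)$ can locally be chosen to depend continuously on $f$. Its smoothness is a Borel condition on its Fourier coefficients.

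**Proposition 5.2.1.** *Let $d\in\{2,3\}$. If $g\in\mathcal A(\mathbb T^d)$ lies in the closure of $[f]$ and $S(f)=S(g)$, then $f\sim g$.*

**Proof.** Let $g_n=h_nfh_n^{-1}\to g$, with $h_n\in\mathrm{Diff}^\infty(\mathbb T^d)$. Replacing $f$ by one of the $g_n$, we may assume that all these Anosov maps have the same linear part $A$. Choose conjugacies $H,H',H_n'$ homotopic to the identity from $A$ to $f,g,g_n$, with $H_n'\to H'$. Then
$$c_n=H_n'^{-1}h_nH\in Z(A).$$
Let $C_n$ be the linear part of $c_n$. It is diagonal in a complex eigenbasis of $A$. We are free to replace $h_n$ by $h_nf^{k_n}$, which replaces $C_n$ by $C_nA^{k_n}$.

Suppose first that the $k_n$ can be chosen so that the matrices $C_nA^{k_n}$ have a bounded subsequence. By (3.2.1) we may then assume that $c_n=c$ is constant. So $h_n\to H'cH^{-1}$ uniformly, and $f\sim g$ by Theorem 2.1(a).

This case always occurs if $d=2$, or if $d=3$ and $A$ has non-real eigenvalues. Indeed, we can choose $k_n$ so that the eigenvalue of $C_nA^{k_n}$ on one real eigenline of $A$ is bounded above and below in modulus. Since the determinant is $\pm1$, the remaining eigenvalue, or pair of conjugate eigenvalues, is then bounded.

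We may thus assume that $d=3$, that the spectrum of $A$ is real, and that no choice of $k_n$ gives a bounded subsequence. Passing to the inverses of $f,g_n,g$ if necessary, assume $|\lambda_1|,|\lambda_2|<1<|\lambda_3|$. Write
$$C_ne_i=\alpha_{n,i}e_i,\qquad|\alpha_{n,i}|=|\lambda_i|^{\tau_{n,i}},\qquad|\alpha_{n,1}\alpha_{n,2}\alpha_{n,3}|=1.$$
Multiplication by $A^k$ adds $k$ to each $\tau_{n,i}$.

If $\tau_{n,2}-\tau_{n,1}$ had a bounded subsequence, the normalization $\tau_{n,1}\in[0,1)$ would give a bounded subsequence of matrices. So, after taking a subsequence and possibly exchanging the indices $1$ and $2$,
$$\tau_{n,2}-\tau_{n,1}\to+\infty. \tag{5.2.1}$$
We now apply Proposition 5.1.1 three times, with different normalizations, taking subsequences as needed.

1. Normalize so that $\tau_{n,1}\in[0,1)$. Then $\alpha_{n,1}\to\alpha\ne0$, $\alpha_{n,2}\to0$ and $|\alpha_{n,3}|\to\infty$. The proposition, with $f_n=f$ and $e=e_3$, shows that $\alpha\,\ell_1\tilde H^{-1}$ is smooth. Hence $\lambda_1\in S(f)$.

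2. Consider the conjugacies $h_n^{-1}$ from $g_n$ to $f$. Their matrices $C_n^{-1}$ satisfy (5.2.1) with the indices exchanged. The same argument gives $\lambda_2\in S(g)$.

3. Normalize $C_n$ so that $\tau_{n,3}\in[0,1)$. Then $\alpha_{n,3}$ has a nonzero limit, and $|\alpha_{n,1}\alpha_{n,2}|$ is bounded above and below. By (5.2.1), one of $|\alpha_{n,1}|,|\alpha_{n,2}|$ tends to infinity. Apply the proposition to $A^{-1}$, $f^{-1}$ and $g_n^{-1}$. The stable space of $A^{-1}$ is $\mathbb Re_3$, so $\lambda_3\in S(f)$.

Since $S(f)=S(g)$, both sets contain all three eigenvalues. Therefore $H^{-1}$ and $H'^{-1}$ are smooth. By Lemma A.2 they are diffeomorphisms, and $f\sim A\sim g$. ∎

Let $(\mathcal V_j)$ be a countable base of $\mathcal A(\mathbb T^d)$, and put
$$I(f)=\big(S(f),\ \{j:\ [f]\cap\mathcal V_j\ne\varnothing\}\big).$$
Each condition $[f]\cap\mathcal V_j\neq\varnothing$ is open in $f$. So $I$ is a Borel map into the product of a countable set with $2^{\mathbb N}$, and it is constant on classes.

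If $I(f)=I(g)$, then $S(f)=S(g)$, and $[f]$ and $[g]$ have the same closure. By Proposition 5.2.1, $f\sim g$. This proves Theorem 2.2 for $d\le3$.

## 6 Dimension four and higher

### 6.1 Skew products

Let $a\in\mathcal A(\mathbb T^m)$. Let $B\in GL(k,\mathbb Z)$ be hyperbolic with a real eigenvalue $\mu>1$, and put $V=\ker(B-\mu)$. For a smooth map $\varphi:\mathbb T^m\to V$ define, as in [L2],
$$F_\varphi(x,y)=(a(x),\,By+\varphi(x)),\qquad(x,y)\in\mathbb T^m\times\mathbb T^k.$$
By Lemma A.3, $F_\varphi$ is Anosov. The continuous function
$$u_\varphi=-\sum_{n\ge0}\mu^{-n-1}\varphi\circ a^n \tag{6.1.1}$$
satisfies $u_\varphi\circ a-\mu u_\varphi=\varphi$. Hence $H_\varphi(x,y)=(x,y+u_\varphi(x))$ is a conjugacy from $F_0$ to $F_\varphi$.

**Lemma 6.1.1.** *Let $\Phi$ be a vector space of smooth maps $\mathbb T^m\to V$ such that $u_\varphi$ is not Lipschitz for any nonzero $\varphi\in\Phi$. Then, for each $\varphi\in\Phi$, only countably many $\varphi'\in\Phi$ give a map $F_{\varphi'}$ which is bi-Lipschitz conjugate to $F_\varphi$.*

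**Proof.** The hypothesis excludes nonzero constants from $\Phi$, so the maps $F_\varphi$ are distinct. Moreover $H_{\varphi''}H_{\varphi'}^{-1}=H_{\varphi''-\varphi'}$ is Lipschitz only if $\varphi'=\varphi''$. Apply Lemma 3.2.1 to the group of bi-Lipschitz homeomorphisms. ∎

**Lemma 6.1.2.** *Let $\mathcal U\subset\mathcal A(\mathbb T^d)$ be open, let $J$ be a nonempty open interval, and let $t\mapsto f_t\in\mathcal U$ be continuous on $J$. Suppose that each class contains $f_t$ for at most countably many $t$. Suppose also that $f_t\sim f_{t'}$ whenever $t-t'$ lies in a given dense subgroup of $\mathbb R$. Then $\sim$ has no complete numerical invariant on $\mathcal U$.*

**Proof.** Let $I:\mathcal U\to\mathbb R$ be Borel and constant on classes. By the Lebesgue density theorem, each set $\{t\in J:I(f_t)<b\}$ is null or has null complement in $J$. So $I(f_t)$ is almost everywhere constant, and $I$ takes the same value on uncountably many classes. ∎

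### 6.2 The four-torus

Let
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\lambda=\frac{3+\sqrt5}{2},\qquad e=(1,\lambda-2),$$
so that $Ae=\lambda e$. Put $\psi(x)=\varepsilon\sin2\pi x_1$ and $a(x)=Ax+\psi(x)e$. We take $\varepsilon>0$ so small that $a$ is Anosov and $\lambda-2\pi\varepsilon>1$. Consider the curve
$$f_t(x,y)=\big(Ax+\psi(x)e,\ Ay+t\psi(x)e\big),\qquad t\in\mathbb R. \tag{6.2.1}$$
This is the family $F_\varphi$ with $B=A$, $\mu=\lambda$ and $\varphi=t\psi e$. Here $u_\varphi=tue$, where $u$ is the bounded solution of $u\circ a-\lambda u=\psi$.

We claim that $u$ is not Lipschitz. The lift of $a$ preserves the line $\mathbb Re$, and acts on it by $se\mapsto\beta(s)e$, where
$$\beta(s)=\lambda s+\varepsilon\sin2\pi s.$$
The function $\kappa(s)=s-u(se)$ satisfies $\kappa\circ\beta=\lambda\kappa$. Hence $\kappa(0)=0$ and
$$\kappa(s)=\lambda^n\kappa(\beta^{-n}(s)).$$
We have $\beta^{-n}(s)\to0$ and $\beta'(0)>\lambda$, so $\lambda^n\beta^{-n}(s)\to0$ for every $s$. If $u$ were Lipschitz, it would follow that $\kappa\equiv0$. This is impossible because $u$ is bounded, and the claim is proved. By Lemma 6.1.1, each class contains $f_t$ for at most countably many $t$.

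On the other hand, for $p,q\in\mathbb Z$ the automorphism $T(x,y)=(x,\,y+(p+qA)x)$ of $\mathbb T^4$ satisfies
$$Tf_t(x,y)=\big(a(x),\ Ay+A(p+qA)x+(t+p+q\lambda)\psi(x)e\big)=f_{t+p+q\lambda}\,T(x,y).$$
The group $\mathbb Z+\lambda\mathbb Z$ is dense in $\mathbb R$. Any neighborhood of $A\times A$ contains $f_t$ for $0<t<1$ if $\varepsilon$ is small enough. Lemma 6.1.2 now proves Theorem 2.2 for $d=4$.

### 6.3 Higher tori and the end of the proof of Theorem 2.2

Let $Q$ be the companion matrix of $\chi(z)=z^3-3z+1$. This polynomial is irreducible and has one root in each of the intervals $(-2,-1)$, $(0,1)$ and $(1,2)$. Since $\chi(0)=1$ and $\chi(1)=-1$, both $Q$ and $Q-I$ lie in $GL(3,\mathbb Z)$.

For each $m\ge2$ fix a hyperbolic matrix $A_m\in GL(m,\mathbb Z)$ whose expanding eigenvalues all have modulus greater than $2$. A suitable power of a direct sum of copies of $A$ and $Q$ will do.

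In Section 6.1 take $a=A_m$, and take any $B$ and $\mu$ with $1<\mu<2$. For $X=(X_1,X_2)\in V^2$ put
$$\varphi_X(x)=X_1\cos2\pi x_1+X_2\cos4\pi x_1,$$
and write $F_X,u_X$ for $F_{\varphi_X},u_{\varphi_X}$.

**Lemma 6.3.1.** *Each bi-Lipschitz conjugacy class contains $F_X$ for at most countably many $X$. If $D\in GL(k,\mathbb Z)$ commutes with $B$, then $F_X\sim F_{DX}$, where $DX=(DX_1,DX_2)$.*

**Proof.** Let $\xi_n=(A_m^T)^n(1,0,\dots,0)$. These are primitive integer vectors, and no eigenvalue of $A_m$ is a root of unity. Hence the vectors $\pm j\xi_n$, for $j=1,2$ and $n\ge0$, are all distinct. A nonzero integer vector cannot lie in the stable space of $A_m^T$, so $|\xi_n|\ge c\,2^n$ for some $c>0$.

By (6.1.1), the Fourier coefficient of $u_X$ at $j\xi_n$ is $-\frac12\mu^{-n-1}X_j$. The Fourier coefficients of a Lipschitz function are $O(1/|\xi|)$. Since $\mu<2$, the function $u_X$ is Lipschitz only if $X=0$, and Lemma 6.1.1 applies.

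For the second assertion use the conjugacy $(x,y)\mapsto(x,Dy)$. ∎

Let $d\ge5$. Take $m=d-3$ and $B=Q$. Let $\mu$ be the root of $\chi$ in $(1,2)$, and fix $0\ne v\in V$. The matrices $Q$ and $Q-I$ act on $V$ as multiplication by $\mu$ and by $\mu-1$.

These two numbers are multiplicatively independent. Indeed, suppose $\mu^p(\mu-1)^q=1$ with integers $(p,q)\ne(0,0)$. Then $pq>0$, because $0<\mu-1<1<\mu$. By irreducibility the same equation holds for the root $\mu'\in(0,1)$. This is impossible, since $|\mu'|<1$ and $|\mu'-1|<1$.

It follows that $\mathbb Z\log\mu+\mathbb Z\log(\mu-1)$ is dense in $\mathbb R$. The curve $f_t=F_{(\exp(t)v,\,0)}$ tends to $A_m\times Q$ as $t\to-\infty$. By Lemma 6.3.1 it satisfies the hypotheses of Lemma 6.1.2 in any neighborhood of this automorphism. The proof of Theorem 2.2 is complete. ∎

### 6.4 Proof of Theorem 2.3

A Borel equivalence relation is *hyperfinite* if it is an increasing union of a sequence of Borel equivalence relations with finite classes. This property passes to Borel subrelations. We need two known facts.

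First, a Borel equivalence relation with countable classes which is reducible to $E_0$ is hyperfinite [DJK].

Second, if $\Gamma$ is a countable dense subgroup of $SL(2,\mathbb R)$, the orbit relation of its action by left translations is not amenable for Haar measure, and hence is not hyperfinite. This is due to Carrière and Ghys [CG]; see [Z] for general Lie groups.

Let $d\ge6$. In Section 6.3 take $m=d-4$ and
$$B=B_0\oplus B_0,\qquad B_0=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad\mu=\frac{1+\sqrt5}{2}.$$
An eigenvector of $B_0$ identifies $V$ with $\mathbb R^2$, so $X$ becomes the real $2\times2$ matrix with columns $X_1,X_2$.

The block matrices in $SL(2,\mathbb Z[B_0])\subset GL(4,\mathbb Z)$ commute with $B$, and act on $V$ as the group $\Gamma=SL(2,\mathbb Z[\mu])$. This group is dense in $SL(2,\mathbb R)$, because $\mathbb Z[\mu]$ is dense in $\mathbb R$ and the elementary matrices generate $SL(2,\mathbb R)$.

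On $SL(2,\mathbb R)$ put $X\,E\,X'$ if $F_X\sim F_{X'}$. By Theorem 2.1(b), $E$ is Borel. By Lemma 6.3.1, its classes are countable and it contains the orbit relation of $\Gamma$. If $\sim$ were reducible to $E_0$, so would be $E$. Then $E$, and with it the orbit relation of $\Gamma$, would be hyperfinite, a contradiction. ∎

## 7 Appendix

We prove here three standard lemmas used above.

**Lemma A.1.** *Let $u\in C^m(B_\rho)$ have modulus of continuity $\omega$. For $1\le i<m$ and $0<\delta\le\rho$,*
$$\|D^iu\|\le C\big(\delta^{-i}\omega(\delta)+\delta^{m-i}\|D^mu\|\big),$$
*where $C$ depends only on $m$ and the dimensions.*

**Proof.** A point $v\in B_\rho$ lies in a closed ball of diameter $\delta$ contained in $B_\rho$. On this ball, the Taylor polynomial of degree $m-1$ of $u-u(v)$ at $v$ is bounded by $\omega(\delta)+\delta^m\|D^mu\|$. Rescale to the unit ball, and use the equivalence of norms on polynomials of degree less than $m$. ∎

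**Lemma A.2.** *Let $f\in\mathcal A(\mathbb T^d)$, and let $K$ be a conjugacy from $f$ to an automorphism of $\mathbb T^d$. If $K$ is smooth, it is a diffeomorphism.*

**Proof.** The function $J=|\det DK|$ is continuous, and it is not identically zero by Sard's theorem. It satisfies $(J\circ f)\,|\det Df|=J$. Thus $f$ has an absolutely continuous invariant probability measure.

A transitive $C^2$ Anosov diffeomorphism with such a measure has an invariant measure with a positive continuous density $J_0$ [B, Theorem 4.14]. The function $J/J_0$ is continuous and invariant, hence constant. So $J$ vanishes nowhere, and the homeomorphism $K$ is a diffeomorphism. ∎

**Lemma A.3.** *The maps $F_\varphi$ of Section 6.1 are Anosov.*

**Proof.** Conjugation by the constant matrix $\operatorname{diag}(I,\delta I)$ turns the derivative cocycle of $F_\varphi$ into
$$\begin{pmatrix}Da&0\\ \delta\,D\varphi&B\end{pmatrix}.$$
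As $\delta\to0$ this converges uniformly to $\operatorname{diag}(Da,B)$, which is a uniformly hyperbolic cocycle over $F_\varphi$. By the cone criterion, uniform hyperbolicity is an open condition on cocycles over a fixed map. ∎
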